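\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\KK}{\mathbb{K}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Der}{\mathrm{Der}}

\title[Global monomialization of first integrals]{Global monomialization of first integrals of Darboux type by smooth blowings-up}
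\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 32S45, 32S65. Secondary: 14E15}

\begin{document}
\maketitle

\section*{Abstract}
Consider $n$ first integrals of Darboux type on a real-analytic, Stein or projective manifold of any dimension. We prove that, over a neighborhood of any compact set, one finite sequence of blowings-up with smooth admissible centers makes their foliation monomial. Neither local nor weighted blowings-up are used. By the same kind of sequence, a foliation defined by arbitrary closed meromorphic $1$-forms becomes logarithmically smooth. This covers Darboux first integrals with exponential factors.

\section{Introduction}

This paper concerns reduction of singularities of foliations in arbitrary dimension. For general foliations, reduction is known on surfaces \cite{Sei} and on threefolds \cite{Can,Pan,MP}. Already in dimension three, an example of Sanz and Sancho shows that blowings-up with smooth centers do not suffice for vector fields \cite[\S1.4]{Pan}. We show that they do suffice, in every dimension, for foliations defined by first integrals of Darboux type.

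Let $M$ be an analytic manifold of dimension $m$ over $\KK=\mathbb{R}$ or $\mathbb{C}$, let $E$ be a simple normal crossing (SNC) divisor, and let $\cK\subset\KK$ be a subfield. A meromorphic $1$-form is of \emph{$\cK$-Darboux type} if near each point it equals $df/f$, where
\[
f=\prod_j g_j^{k_j},\qquad k_j\in\cK,\quad g_j\not\equiv0 \text{ analytic}.
\]
The multi-valued function $f$ is then a first integral of every singular distribution annihilated by the form. A blowing-up is \emph{admissible} if its center is smooth and has normal crossings with the divisor. Belotto da Silva posed the following problem for germs at a point; it is the strong form of \cite[Problem 1.2]{B3}.

\begin{problem}\label{prb}
Let $\theta$ be a singular distribution with $n$ independent first integrals of $\cK$-Darboux type. Find a finite composite of admissible blowings-up after which $\theta$ has, at every point, $n$ independent monomial first integrals in coordinates adapted to the divisor.
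\end{problem}

The main theorem of \cite{B3} achieves this with finitely many sequences of \emph{local} blowings-up. Abramovich, Belotto da Silva, Temkin and W{\l}odarczyk \cite{ABTW} obtained a global monomialization, but by \emph{weighted} blowings-up of an ambient space, and their model is an orbifold. We solve Problem \ref{prb} as it stands, and not only for germs.

\begin{theorem}\label{thm:main}
Let $M$ be a connected manifold which is real-analytic, Stein or complex projective. Let $E$ be an SNC divisor and $S\subset M$ a compact set. Let $\omega_1,\dots,\omega_n$ be closed meromorphic $1$-forms on $M$ with $\omega_1\wedge\dots\wedge\omega_n\not\equiv0$. Then there are an open neighborhood $M_0$ of $S$ and a finite composite of admissible blowings-up $\sigma:(\widetilde M,\widetilde E)\to(M_0,E)$ such that the following holds at every point $q\in\widetilde M$.
\begin{enumerate}
\item Let $u_1,\dots,u_l$ be equations of the components of $\widetilde E$ through $q$. For each $j\le n$,
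\[
\sigma^*(\omega_1\wedge\dots\wedge\omega_j)=u^{a_j}\,\Theta_j,\qquad a_j\in\mathbb{Z}^l,
\]
where $\Theta_j$ is a section of $\Omega^j_{\widetilde M}(\log\widetilde E)$ that does not vanish at $q$. The sheaf $\theta_j$ of logarithmic vector fields annihilated by $\sigma^*\omega_1,\dots,\sigma^*\omega_j$ is a subbundle of $\Der_{\widetilde M}(-\log\widetilde E)$.
\item Suppose that the $\omega_i$ are of $\cK$-Darboux type. Then there are coordinates $x=(x_1,\dots,x_m)$ centered at $q$, with $\widetilde E=\{x_1\cdots x_l=0\}$, and linearly independent $\alpha_1,\dots,\alpha_n\in\cK^m$ such that, for each $j\le n$, the sheaf $\theta_j$ consists of the logarithmic vector fields that annihilate $x^{\alpha_1},\dots,x^{\alpha_j}$. If $\cK=\mathbb{Q}$, one can take $\alpha_i\in\mathbb{N}^m$.
\end{enumerate}
\end{theorem}

Taking for $M$ a small ball and $S=\{p\}$ solves Problem \ref{prb} for germs. In particular, the finite collection of morphisms in the main theorem of \cite{B3} can be replaced by a single proper one. Part (1) also applies to first integrals $\exp(g/h)\prod g_j^{k_j}$, which \cite{B3} excludes. For these, part (2) is false:

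\begin{example}
For $f=ye^{1/x}$ we have $df/f=x^{-1}(x\,dy/y-dx/x)$, which satisfies (1) with $E=\{xy=0\}$. The origin is a saddle-node, and blowing up a saddle-node produces another one. So no sequence of blowings-up makes this foliation monomial.
\end{example}

Following \cite{ABTW}, we call an involutive subbundle of the logarithmic tangent bundle \emph{log-smooth}. Our method applies to any pull-back of such a distribution.

\begin{theorem}\label{thm:pull}
Let $M$, $E$, $S$ be as in Theorem \ref{thm:main}. Let $\cG$ be a log-smooth distribution on an analytic manifold $B$ with an SNC divisor $D$, let $\phi:M\to B$ be an analytic map with $\phi(M)\not\subset D$, and let $\cI\neq0$ be a coherent ideal on $M$. Over a neighborhood of $S$ there is a finite composite $\sigma$ of admissible blowings-up such that $(\phi\circ\sigma)^{-1}\cG$ is log-smooth and $\sigma^*\cI$ is monomial.
\end{theorem}

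For $\phi=\mathrm{id}$, this principalizes an ideal by smooth blowings-up so that a given log-smooth distribution, of any rank, is again log-smooth at the end. For projective $M$ and $B$ one may allow $\phi$ to be rational, by first removing its indeterminacy. Hence a foliation on a projective manifold that is log-smooth on some smooth projective birational model is also log-smooth on a model reached by admissible blowings-up.

\subsection{Local, weighted and smooth blowings-up}
Local monomialization is known for morphisms as well as for first integrals; see \cite{BB} and the work of Cutkosky cited there. Global results with smooth centers were known for morphisms of threefolds \cite{Cut}, and for ideals in the presence of a foliation of rank one \cite{B1}. For rational first integrals on a projective manifold, weak toroidalization \cite{AK} gives a smooth model, but does not give it as a composite of smooth blowings-up. The closest result to ours is that of \cite{ABTW}, which contains the orbifold versions of Theorem \ref{thm:pull} and of the monomiality of $\theta_n$. Belotto da Silva and Spicer \cite{BS} have extended it, again with orbifolds, to pull-backs of locally free log canonical foliations.

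\begin{remark}
The construction of \cite{ABTW} is functorial and applies to all complex manifolds. Ours depends on choices, and it may blow up points where the foliation is already regular. The hypothesis on $M$ is used only in Proposition \ref{prop:flag}; we do not know whether it can be dropped.
\end{remark}

\subsection{Overview of the proof}
We work with a \emph{chain} $\cF_0\subset\cF_1\subset\dots\subset\cF_d$ of log-smooth distributions whose ranks increase by one. The technical result, Theorem \ref{thm:tech}, resolves an ideal $\cI$ by smooth centers that keep the whole chain log-smooth. It is proved by induction on $d$. Each step involves derivatives in the single direction $\cF_1/\cF_0$, and this is why no weights are needed. All the auxiliary ideals are defined globally, so there are no local choices to glue.

Every center lies in the zero set of the current transform of $\cI$. If $\cI$ is the ideal of a submanifold $X$, we therefore get smooth blowings-up of $X$ itself, after which the chain restricts to a chain on $X$. We use this twice. An embedding of $M$ in a toric variety produces a chain of maximal length on a blowing-up of $M$. With that chain available, we then treat the graph of the first integrals.

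Several ingredients come from earlier work. The generalized Fitting ideals, the centers they single out and the order of tangency are due to Belotto da Silva \cite{B1,B2}. The two steps of Section \ref{sec:overview} follow the scheme of his rank one theorem \cite{B1}, which is essentially the case of a chain $0\subset\cF_1$. The passage to a graph comes from \cite{ATW,ABTW}, and Lemma \ref{lem:blow} is the unweighted case of a result of \cite{ABTW}. Stopping a principalization when the center fills a subvariety is the device of \cite{EV}. What is new is a relative form of the rank one argument that can be iterated along a chain, together with the construction of the chains.

\section{Notation and background}

\subsection{Blowings-up}
An SNC divisor $D$ on a manifold $P$ is a finite ordered family of smooth closed hypersurfaces with normal crossings, called its components. A submanifold $X$ is \emph{transverse} to $D$ if, at each of its points, the equations of the components through that point restrict to part of a coordinate system on $X$. An ideal is \emph{monomial} if it is locally generated by one monomial in these equations.

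Let $\sigma:(P',D')\to(P,D)$ be an admissible blowing-up with center $C$. The divisor $D'$ consists of the strict transform of $D$ and the exceptional divisor, whose local equation we denote by $e$. Centers of codimension one are allowed; they only enlarge the divisor. We use two standard facts.
\begin{enumerate}
\item[(B1)] A logarithmic vector field that preserves the ideal $\cI_C$ lifts to a logarithmic vector field on $P'$.
\item[(B2)] Logarithmic forms pull back to logarithmic forms, and a generator in top degree pulls back to a power of $e$ times a generator.
\end{enumerate}

Everything takes place over a neighborhood of a compact set $S$, which is replaced by its preimage after each blowing-up. Since blowings-up are proper, shrinking the neighborhood at any stage amounts to shrinking the initial one. We do this finitely many times without comment.

\subsection{Chains of singular distributions}
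A \emph{log-smooth distribution} on $(P,D)$ is a subbundle $\cF\subset\Der_P(-\log D)$ closed under the Lie bracket. A \emph{chain} of length $d$ is a sequence $\cF_0\subset\dots\subset\cF_d$ of log-smooth distributions with $\operatorname{rk}\cF_{k+1}=\operatorname{rk}\cF_k+1$. A \emph{flag} is a chain from $0$ to $\Der_P(-\log D)$.

Let $(M,E)$ be another pair and $\phi:M\to P$ a map with $\phi^{-1}(D)$ nowhere dense. The \emph{pull-back} $\phi^{-1}\cF$ is the sheaf of vector fields in $\Der_M(-\log E)$ that $d\phi$ sends into $\cF$ at the points outside $\phi^{-1}(D)$. It suffices to test this on a dense open set. The pull-back is involutive, by the Frobenius theorem on $P\setminus D$. A subbundle of $\Der_M(-\log E)$ that agrees with $\phi^{-1}\cF$ on a dense open set is equal to it. The \emph{transform} of $\cF$ by a blowing-up $\sigma$ is $\cF'=\sigma^{-1}\cF$.

\subsection{Resolution of an ideal}
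Ideals are coherent, and $V(\cI)$ denotes the zero set of $\cI$. If $C\subset V(\cI)$, that is, $\cI\subset\cI_C$, the \emph{transform} of $\cI$ is
\[
\cI'=e^{-1}\sigma^*\cI .
\]
We always divide by the first power of $e$. A \emph{resolution} of $\cI=\cI_0$ is a finite sequence of admissible blowings-up with centers $C_t\subset V(\cI_t)$, where $\cI_{t+1}=\cI_t'$, such that the last transform is the unit ideal. The total transform of $\cI$ is then monomial. We need the functorial form of Hironaka's theorem for marked ideals with marking $1$; see \cite[Theorem 1.3]{BM} and, for the real and complex analytic setting, also \cite{W}.

\begin{theorem}\label{thm:Hir}
Let $\cI$ be an ideal with nonzero stalks on $(P,D)$, and let $U\subset P$ be open and relatively compact. Then $\cI|_U$ has a resolution. It can be assigned to $(U,D|_U,\cI|_U)$ in a way that commutes with pull-back by surjective local analytic isomorphisms.
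\end{theorem}

\section{Monomial first integrals}

This section is local. It reduces part (2) of Theorem \ref{thm:main} to part (1). We work at a point where $E=\{x_1\cdots x_l=0\}$.

\begin{lemma}\label{lem:closed}
A closed meromorphic $1$-form with poles in $E$ can be written
\[
\omega=\sum_{i\le l}\lambda_i\frac{dx_i}{x_i}+dh,
\]
where $\lambda_i\in\KK$ and $h$ is meromorphic with poles in $E$. The residues $\lambda_i$ are locally constant along the components of $E$. Up to an analytic function, $h$ is independent of all choices. If $\omega$ is of $\cK$-Darboux type, then $\lambda_i\in\cK$ and $h$ is analytic.
\end{lemma}

\begin{proof}
Expand $\omega=\sum_b x^b\sum_{i\le m}c_{b,i}\,dx_i/x_i$ as a Laurent series. Closedness means that $c_b=h_b\,b$ for each $b\neq0$, with $h_b\in\KK$. The series $h=\sum_{b\ne0} h_bx^b$ converges because $|h_b|\le\max_i|c_{b,i}|$, and $c_{0,i}=0$ for $i>l$. This gives the decomposition. In fixed coordinates, $\lambda$ and $dh$ are unique. The assertions on $\lambda$ and $h$ follow, since the logarithmic differential of a unit is exact.

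Now let $\omega=\sum k_j\,dg_j/g_j$. At a general point of $\{x_i=0\}$, each $g_j$ is a unit times a power $x_i^{m_j}$. Hence $\lambda_i=\sum k_jm_j$, and $h$ has no pole along $\{x_i=0\}$.
\end{proof}

The splitting of the Taylor series in the next proof is borrowed from \cite{B3}.

\begin{lemma}\label{lem:mon}
Let $\omega_1,\dots,\omega_n$ be forms of $\cK$-Darboux type with poles in $E$ that satisfy conclusion (1) of Theorem \ref{thm:main} with $\sigma=\mathrm{id}$. Then there are coordinates and independent exponents $\alpha_j\in\cK^m$ as in the first assertion of conclusion (2). Moreover, each $\alpha_j$ lies in $\mathbb{N}^m$ or is the vector of residues of $\omega_j$.
\end{lemma}

\begin{proof}
By induction on $j$, we construct coordinates $(x,w)$, with $x=(x_1,\dots,x_k)$ and $k\ge l$, and independent $\alpha_1,\dots,\alpha_j\in\cK^k$, such that:
\begin{itemize}
\item for $i\le j$, the sheaf $\theta_i$ is the annihilator of $x^{\alpha_1},\dots,x^{\alpha_i}$;
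\item the space $V=\{\gamma\in\KK^k:\gamma\cdot\alpha_i=0\text{ for }i\le j\}$ projects injectively to the first $l$ coordinates.
\end{itemize}
For $j=0$ take $k=l$. Assume these conditions for some $j<n$. The fields $Y_\gamma=\sum\gamma_ix_i\partial_{x_i}$, $\gamma\in V$, together with the $\partial_{w_i}$, span a subbundle of $\theta_j$ of rank $m-j$. So they generate $\theta_j$. For $\gamma\in V$ and a unit $U$ with $U(0)=1$, the coordinate change
\begin{equation}\label{eq:change}
\tilde x_i=x_iU^{\gamma_i}
\end{equation}
preserves $E$ and the monomials $x^{\alpha_1},\dots,x^{\alpha_j}$. Write $\omega=\omega_{j+1}=\sum\lambda_i\,dx_i/x_i+dh$, with $\lambda\in\cK^l\times\{0\}$, $h$ analytic and $h(0)=0$.

\emph{Case 1: $\lambda$ is not orthogonal to $V$.} Choose $\gamma\in V$ with $\gamma\cdot\lambda=1$ and apply \eqref{eq:change} with $U=e^h$. Then $\omega=\sum\lambda_i\,d\tilde x_i/\tilde x_i$, and we set $\alpha_{j+1}=\lambda$.

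\emph{Case 2: $\lambda\perp V$.} Delete from the Taylor series of $h$ all monomials $x^b$ with $b\perp V$, and call the resulting convergent series $h_1$. Then $\omega(Y)=Yh_1$ for $Y\in\theta_j$. These functions generate the ideal of coefficients of $\Theta_j\wedge\omega$, which by hypothesis is $(x^a)$ with $a\in\mathbb{N}^l\times\{0\}$. Each monomial of $h_1$ is sent to a nonzero term by some $Y_\gamma$ or some $\partial_{w_i}$, and these operators cause no cancellation between different monomials. Hence $h_1=x^aT$ with $T$ analytic.

If $T(0)\ne0$, then $x^a$ occurs in $h_1$, so $\gamma\cdot a=1$ for some $\gamma\in V$. Applying \eqref{eq:change} with $U=T/T(0)$ gives $h_1=T(0)\tilde x^a$, and we set $\alpha_{j+1}=a$.

If $T(0)=0$, then $x^{-a}Y_\gamma h_1=(\gamma\cdot a)T+Y_\gamma T$ vanishes at $0$ for every $\gamma\in V$. So some $\partial_{w_i}T$ is a unit. Replace $w_i$ by the new coordinate $x_{k+1}=T$ and set $\alpha_{j+1}=(a,1)$. The space $V$ is replaced by $\{(\gamma,-\gamma\cdot a):\gamma\in V\}$.

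In every case $\alpha_{j+1}$ is independent of the previous exponents, the injectivity persists, and $\theta_{j+1}$ is the annihilator of $x^{\alpha_{j+1}}$ in $\theta_j$.
\end{proof}

\section{Aligned ideals and aligned blowings-up}\label{sec:aligned}

Let $\cF$ be a log-smooth distribution on $(P,D)$. For $k\ge1$, let $\Gamma_{\cF,k}(\cI)$ be the ideal generated by $\cI$ and by all determinants $\det(Y_ag_b)_{a,b\le k}$ with $Y_a\in\cF$ and $g_b\in\cI$. Put $\Gamma_{\cF,0}(\cI)=\cO$. Modulo $\cI$, the expression $Yg$ is $\cO$-bilinear. So it suffices to take the $Y_a$ from a basis and the $g_b$ from a set of generators, and these ideals are coherent. They increase with $\cF$ and with $\cI$. In this section we omit $\cF$ from the notation.

\begin{definition}
The ideal $\cI$ is \emph{aligned with $\cF$, of type $r$}, if
\[
\Gamma_{r}(\cI)=\cO\qquad\text{and}\qquad\Gamma_{r+1}(\cI)=\cI .
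\]
A submanifold is aligned, of type $r$, if its ideal is.
\end{definition}

Type $0$ means that $\cI$ is invariant under $\cF$. In particular, every ideal has type $0$ for the zero distribution.

An \emph{$r$-frame} $(y;\partial;\delta)$ for $\cI$ at $p\in V(\cI)$ consists of $y_1,\dots,y_r\in\cI_p$ and a basis $\partial_1,\dots,\partial_r,\delta_1,\dots,\delta_s$ of $\cF_p$ such that
\[
\det(\partial_iy_j)(p)\ne0\qquad\text{and}\qquad \delta_ly_j\in\cI_p\ \text{ for all } l,j.
\]
If $\Gamma_r(\cI)=\cO$, there is an $r$-frame at each point of $V(\cI)$, even one with $\delta_ly_j=0$: choose an invertible minor and correct the other basis vectors by combinations of the $\partial_i$. An $r$-frame for $\cI$ is also one for any larger ideal that vanishes at $p$. We write $Y(\cI)$ for the ideal generated by the $Yg$, $g\in\cI$.

\begin{lemma}\label{lem:frame}
If $(y;\partial;\delta)$ is an $r$-frame for $\cI$ at $p$, then
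\[
\Gamma_{r+1}(\cI)=\cI+\sum_l\delta_l(\cI)\quad\text{at }p.
\]
If moreover $\cI$ has type $r$, then every $Y\in\cF_p$ with $Yy_1,\dots,Yy_r\in\cI_p$ preserves $\cI_p$.
\end{lemma}

\begin{proof}
Suppose that all $Yy_j$ lie in $\cI$, and let $g\in\cI$. The determinant with rows $\partial_1,\dots,\partial_r,Y$ and columns $y_1,\dots,y_r,g$ is congruent to $\det(\partial_iy_j)\,Yg$ modulo $\cI$. So $Yg\in\Gamma_{r+1}(\cI)$. Conversely, every minor of size $r+1$ formed with the given basis has a row $\delta_l$.
\end{proof}

Consider an admissible blowing-up $\sigma$ with center $C$, and a point $q$ over $p\in C$. We choose the exceptional equation $e$ at $q$ to be the pull-back of an element of $\cI_{C,p}$, and we omit $\sigma^*$ in front of functions. For vector fields $Y,\delta$ at $p$ and $g\in\cI_{C,p}$ we have
\begin{equation}\label{eq:leib}
(eY)\Big(\frac ge\Big)=Yg-\frac ge\,Ye,\qquad
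\delta\Big(\frac ge\Big)=\frac{\delta g}{e}-\frac ge\,\frac{\delta e}{e}.
\end{equation}
The function $Ye$ is analytic at $q$, and so is $\delta e/e$ when $\delta$ preserves $\cI_C$.

\begin{lemma}\label{lem:blow}
If $C$ has type $r$, then $\cF'$ is log-smooth. For any $r$-frame $(y;\partial;\delta)$ for $\cI_C$ at $p$, the fields $e\partial_i$ and $\delta_l$ form a basis of $\cF'_q$.
\end{lemma}

\begin{proof}
These fields preserve $\cI_C$, so they lift by (B1). They generate $\cF$ off the exceptional divisor. It remains to show that they are independent in the fiber of $\Der_{P'}(-\log D')$ at $q$.

Suppose that $e\sum a_i\partial_i+\sum b_l\delta_l$ vanishes in this fiber, where $a_i,b_l\in\KK$. By (B2), the fiber maps to that of $\Der_P(-\log D)$ at $p$, and the image of our combination is $\sum b_l\delta_l(p)$. So $b=0$. Put $Y=\sum a_i\partial_i$. The field $eY$ vanishes at $q$ as a logarithmic vector field. Hence $(eY)(e)/e=Ye$ and $(eY)(y_j/e)$ vanish at $q$. By \eqref{eq:leib}, $Yy_j(p)=0$ for all $j$, and so $a=0$.
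\end{proof}

\begin{lemma}\label{lem:trans}
Let $C$ have type $r$, and let $\cI\subset\cI_C$ satisfy $\Gamma_r(\cI)=\cO$.
\begin{enumerate}
\item If $q\in V(\cI')$ and $(y;\partial;\delta)$ is an $r$-frame for $\cI$ at $p$, then $(y/e;e\partial;\delta)$ is an $r$-frame for $\cI'$ at $q$.
\item We have $\Gamma_r(\cI')=\cO$ and $\Gamma_{r+1}(\cI')=\Gamma_{r+1}(\cI)'$. In particular, if $\cI$ has type $r$, so does $\cI'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The frame is also a frame for $\cI_C$, so Lemma \ref{lem:blow} applies. The functions $y_j/e\in\cI'$ vanish at $q$, and (1) follows from \eqref{eq:leib}.

In (2), the transform is defined because $\Gamma_{r+1}(\cI)\subset\Gamma_{r+1}(\cI_C)=\cI_C$. The assertions are clear outside $V(\cI')$ and outside the exceptional divisor. At the remaining points, (1) gives $\Gamma_r(\cI')=\cO$, and Lemma \ref{lem:frame} and \eqref{eq:leib} give
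\[
\Gamma_{r+1}(\cI')=\cI'+\sum_l\delta_l(\cI')=e^{-1}\sigma^*\Big(\cI+\sum_l\delta_l(\cI)\Big).\qedhere
\]
\end{proof}

\section{Main invariant of an ideal along a chain}\label{sec:inv}

Let $\cF_0\subset\cF_1$ be a chain of length one, and let $\cI$ have type $r$ for $\cF_0$. Define
\[
\Delta\cI=\Gamma_{\cF_1,r+1}(\cI).
\]
This ideal is defined globally, but it is computed by a single vector field. At $p\in V(\cI)$, choose an $r$-frame $(y;\partial;\delta)$ for $\cI$ and $\cF_0$ with $\delta_ly_j=0$. Complete it to a basis of $\cF_{1,p}$ by a field $\xi$ with $\xi y_j=0$ for all $j$. By Lemma \ref{lem:frame}, every ideal $\cJ\supset\cI$ of type $r$ for $\cF_0$ is preserved by the $\delta_l$ and satisfies
\begin{equation}\label{eq:xi}
\Delta\cJ=\cJ+\xi(\cJ)\quad\text{at }p.
\end{equation}

\begin{lemma}\label{lem:Delta}
Let $\cI$ have type $r$ for $\cF_0$.
\begin{enumerate}
\item The ideal $\Delta\cI$ has type $r$ for $\cF_0$.
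\item If $\Delta\cI=\cI$, then $\cI$ has type $r$ for $\cF_1$. If $\Delta\cI=\cO$, then $\cI$ has type $r+1$ for $\cF_1$.
\item Let $C\subset V(\cI)$ be a submanifold. If $\cI$ and $C$ are aligned with $\cF_1$ and have the same type for $\cF_1$, then $C$ has type $r$ for $\cF_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The bracket $[\delta_l,\xi]$ lies in $\cF_1$ and annihilates the $y_j$. So it is a combination of $\xi$ and the $\delta$'s. For $g\in\cI$ we get $\delta_l\xi g=\xi\delta_lg+[\delta_l,\xi]g\in\Delta\cI$. Thus the $\delta_l$ preserve $\Delta\cI$, and Lemma \ref{lem:frame} applies.

(2) The first claim holds because $\Gamma_{\cF_1,r}(\cI)\supset\Gamma_{\cF_0,r}(\cI)=\cO$. For the second, use a basis of $\cF_1$ that extends one of $\cF_0$. A minor of size $r+2$ then has at least $r+1$ rows from $\cF_0$. Expanding along the remaining row gives $\Gamma_{\cF_1,r+2}(\cI)\subset\Gamma_{\cF_0,r+1}(\cI)=\cI$.

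(3) Let $p\in C$. A frame for $\cI$ and $\cF_1$ is also one for $\cI_C$. By the second assertion of Lemma \ref{lem:frame}, every field of $\cF_{1,p}$ that preserves $\cI$ therefore preserves $\cI_C$. Apply this to the fields $\delta_l$ of an $r$-frame for $\cI$ and $\cF_0$. That frame is also one for $\cI_C$, so Lemma \ref{lem:frame} gives the claim.
\end{proof}

By (1), we can iterate $\Delta$. Each stalk of the increasing sequence $\Delta^i\cI$ stabilizes. If $\Delta^{i+1}\cI=\Delta^i\cI$ at a point, the same holds nearby, by coherence. Since $S$ is compact, the following number is finite.

\begin{definition}
The \emph{tangency order} $\nu(\cI)$ is the least $\nu\ge0$ such that $\Delta^{\nu+1}\cI=\Delta^\nu\cI$ in a neighborhood of $S$.
\end{definition}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:pull}}

Both theorems will be deduced from the following result, which is proved in Sections \ref{sec:overview}--\ref{sec:drop}.

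\begin{theorem}\label{thm:tech}
Let $\cF_0\subset\dots\subset\cF_d$ be a chain on $(P,D)$, and let $S\subset P$ be compact. Let $\cI$ be an ideal with nonzero stalks, of type $r$ for $\cF_0$. Over a neighborhood of $S$, the ideal $\cI$ has a resolution in which every center is aligned with the current transform of each $\cF_k$, and has type $r$ for that of $\cF_0$.
\end{theorem}

By Lemma \ref{lem:blow}, the transforms of the $\cF_k$ form a chain at every stage. The case $\cF_0=0$ reads as follows.

\begin{corollary}\label{cor:princ}
Given a chain that starts at $0$, any ideal with nonzero stalks can be made monomial by admissible blowings-up whose centers are aligned with all members of the chain.\qed
\end{corollary}

In the rest of this section we enlarge $S$ so that it is connected, and we use connected neighborhoods.

\subsection{Restricting a chain to a submanifold}

\begin{proposition}\label{prop:sub}
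Let $\cF_0\subset\dots\subset\cF_d$ be a chain on $(P,D)$. Let $\iota:X\to P$ be a closed connected submanifold that is transverse to $D$ and aligned with $\cF_0$, and let $S\subset X$. Over a neighborhood of $S$ there is a finite composite $\sigma$ of admissible blowings-up of $(X,D|_X)$ such that the pull-backs $(\iota\circ\sigma)^{-1}\cF_k$ form a chain, once repetitions are deleted.
\end{proposition}

\begin{proof}
We may assume that $X$ has positive codimension. Apply Theorem \ref{thm:tech} to $\cI_X$, and shrink $P$ so that $X$ stays connected. Suppose that at stage $t$ the ideal $\cI_t$ is that of a connected submanifold $X_t$ transverse to $D_t$. Then $C_t\subset X_t$.

Assume that $C_t\neq X_t$, so that $C_t$ has positive codimension in $X_t$. At a point of $C_t$, the equations of $X_t$ and of the components of $D_t$ containing $C_t$ have independent differentials. They therefore extend to a minimal system of generators of $\cI_{C_t}$. The equations of the other components restrict to part of a coordinate system on $C_t$. So there are coordinates in which $X_t$, $C_t$ and the components of $D_t$ are all coordinate subspaces. It follows that $C_t$ is an admissible center in $X_t$. It also follows that the strict transform $X_{t+1}$ is the blowing-up of $X_t$ along $C_t$, is connected and transverse to $D_{t+1}$, and has ideal $\cI_{t+1}$.

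The last transform of $\cI_X$ is the unit ideal, so $C_t=X_t$ for some $t$. We stop at this stage. Now $X_t$ is aligned with the transform $\cF_{k,t}$ of every $\cF_k$. By transversality, the logarithmic tangent bundle of $X_t$ is a subbundle of $\Der_{P_t}(-\log D_t)|_{X_t}$. In a frame for $X_t$ and $\cF_{k,t}$, the fields $\delta_l$ are tangent to $X_t$, while the $\partial_i$ are independent in the normal bundle. Hence $\cF_{k,t}|_{X_t}$ meets the logarithmic tangent bundle of $X_t$ in the subbundle spanned by the $\delta_l$. This subbundle agrees with $(\iota\circ\sigma)^{-1}\cF_k$ off $D_t$, and hence everywhere. The ranks of consecutive intersections differ by at most one.
\end{proof}

\subsection{Existence of a flag}

On a coordinate ball adapted to $E$, the fields $x_i\partial_{x_i}$ ($i\le l$) and $\partial_{x_i}$ ($i>l$) already define a flag. So the next result is not needed for germs.

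\begin{proposition}\label{prop:flag}
Let $M$, $E$, $S$ be as in Theorem \ref{thm:main}. After finitely many admissible blowings-up over a neighborhood of $S$, the manifold carries a flag.
\end{proposition}

\begin{proof}
There is an embedding $\psi_0:M\to\mathbb{P}^{N_0}(\KK)$ with locally closed image. This follows from Grauert's theorem \cite{Gr} in the real case, and from the embedding theorem for Stein manifolds in the Stein case. Let $E_1,\dots,E_c$ be the components of $E$. For some $k\ge0$, each line bundle $\cO(E_i)\otimes\psi_0^*\cO(k)$ is generated near $S$ by finitely many sections. In the projective case this is Serre's theorem. In the other two cases it is Cartan's Theorem A, with $k=0$ (see \cite{Car,Gr} for $\KK=\mathbb{R}$). These sections define maps $\psi_i:M\to\mathbb{P}^{N_i}$, and we get an embedding
\[
\psi=(\psi_0,\dots,\psi_c):M\to Q=\mathbb{P}^{N_0}\times\dots\times\mathbb{P}^{N_c}.
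\]
We have $\cO(E_i)\cong\psi^*L_i$, where $L_i=\mathrm{pr}_i^*\cO(1)\otimes\mathrm{pr}_0^*\cO(-k)$.

The product of the linear groups acts transitively on $Q$. By Sard's theorem, for general homogeneous coordinates on the factors, the pull-backs of the coordinate hyperplanes form an SNC divisor together with $E$. Add them to $E$, by blowings-up of codimension one.

The total space $P$ of $L_1\oplus\dots\oplus L_c$ is a smooth toric variety. Its toric boundary $D$ consists of the preimages of the coordinate hyperplanes and of the hypersurfaces where the component in some $L_i$ vanishes. If $z_1,\dots,z_N$ are coordinates on the torus, the commuting fields $z_i\partial_{z_i}$ form a basis of $\Der_P(-\log D)$. So they define a flag. The map $\psi$ and the canonical sections of the $\cO(E_i)$ embed $M$ in $P$, transversally to $D$ and with $D|_M=E$. Replace $P$ by an open subset in which $M$ is closed. Since $M$ is aligned with the zero distribution, Proposition \ref{prop:sub} applies. The chain it provides runs from $0$ to the full logarithmic tangent bundle.
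\end{proof}

\subsection{Pull-back of a chain}

\begin{proposition}\label{prop:pull}
Suppose that $(M,E)$ carries a flag. Let $\cG_0\subset\dots\subset\cG_n$ be a chain on $(B,D)$, and let $\phi:M\to B$ satisfy $\phi(M)\not\subset D$. Over a neighborhood of $S$ there is a finite composite $\sigma$ of admissible blowings-up such that all the $(\phi\circ\sigma)^{-1}\cG_i$ are members of one chain that starts at $0$.
\end{proposition}

\begin{proof}
By Corollary \ref{cor:princ}, we may assume that $\phi^*\cI_D$ is monomial and that we still have a flag $\cF_0\subset\dots\subset\cF_m$. We use the logarithmic product of $M$ and $B$ (cf.\ \cite{KS}). Let $s_i$ be the canonical section of the line bundle $L_i=\cO(D_i)$, where the $D_i$ are the components of $D$. Let $P$ be the set of triples $(x,b,\tau)$, where $x\in M$, $b\in B$, and $\tau=(\tau_i)$ is a family of linear isomorphisms
\[
\tau_i:(L_i)_{\phi(x)}\to(L_i)_b\qquad\text{with}\qquad\tau_i\big(s_i(\phi(x))\big)=s_i(b).
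\]
Let $\pi:P\to M$ and $\rho:P\to B$ be the projections. Let $X\cong M$ be the image of the section $x\mapsto(x,\phi(x),\mathrm{id})$ of $\pi$. We only use a neighborhood of $X$ in $P$.

Fix $x_0\in M$ and coordinates $z$ at $\phi(x_0)$ in which $D=\{z_1\cdots z_c=0\}$. For a component of $D$ that misses $\phi(x_0)$, the equation above determines $\tau_i$. For the other components it reads $z_i(b)=\tau_i\,z_i(\phi(x))$. So $P$ is a manifold with local coordinates $(x,\tau_1,\dots,\tau_c,z_{c+1},z_{c+2},\dots)$, and $\pi$ is a submersion. We give $P$ the SNC divisor $D_P=\pi^{-1}(E)$, to which $X$ is transverse. For $i\le c$,
\[
\rho^*\frac{dz_i}{z_i}=\frac{d\tau_i}{\tau_i}+\pi^*\phi^*\frac{dz_i}{z_i},
\]
and the last term is the pull-back of a logarithmic form on $M$. Therefore $\Omega^1_P(\log D_P)=\pi^*\Omega^1_M(\log E)\oplus\rho^*\Omega^1_B(\log D)$. Dually,
\[
\Der_P(-\log D_P)=\pi^*\Der_M(-\log E)\oplus\rho^*\Der_B(-\log D),
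\]
where the second summand is the ordinary tangent bundle to the fibers of $\pi$. Off $D_P$, the map $(\pi,\rho)$ is a local isomorphism to $M\times B$. So the subbundles $\cF_k\oplus\cG_i$ are involutive, and we have a chain
\[
0\oplus\cG_0\subset\cF_1\oplus\cG_0\subset\dots\subset\cF_m\oplus\cG_0\subset\cF_m\oplus\cG_1\subset\dots\subset\cF_m\oplus\cG_n .
\]
As $X$ is a section of $\pi$, the first member injects into the normal bundle of $X$ at every point. Hence $X$ is aligned with it, of type $\operatorname{rk}\cG_0$, and Proposition \ref{prop:sub} applies. Off $E$, the submanifold $X$ is the graph of $\phi$. So the first member pulls back to $0$, and $\cF_m\oplus\cG_i$ pulls back to $\phi^{-1}\cG_i$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:pull} (assuming Theorem \ref{thm:tech})}
Apply Proposition \ref{prop:flag}, then Proposition \ref{prop:pull} with $n=0$, and then Corollary \ref{cor:princ} to the resulting chain and the pull-back of $\cI$.\qed

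\subsection{Proof of Theorem \ref{thm:main} (assuming Theorem \ref{thm:tech})}
We keep the same notation for objects and their pull-backs.

\medskip\noindent\emph{Preparation.} By Proposition \ref{prop:flag}, we may assume that there is a flag. By Corollary \ref{cor:princ}, we can then make finitely many ideals monomial and still have a flag.

First do this for the ideals of denominators $\{g:g\omega_j\text{ is analytic}\}$, so that the $\omega_j$ have poles in $E$. By Lemma \ref{lem:closed}, there is a finite open cover $\{U_\beta\}$ on which
\[
\omega_j=\eta_{j,\beta}+dh_{j,\beta},
\]
where $\eta_{j,\beta}$ is closed and logarithmic and the differences $h_{j,\beta}-h_{j,\beta'}$ are analytic. The fractional ideals $\cO+\cO h_{j,\beta}$ therefore glue. Multiply them by a power of $\cI_E$ and make them monomial. Then, at each point, $h_{j,\beta}$ or its inverse is analytic. So $h_{j,\beta}$ is an analytic map to $\mathbb{P}^1$.

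If the forms are of $\mathbb{Q}$-Darboux type, we take one more step. The residues of $\omega_j$ take finitely many values near $S$. So a multiple of its divisor of residues has the form $R_j^+-R_j^-$, with $R_j^\pm$ effective, integral and supported on $E$. Make the ideals $\cO(-R_j^+)+\cO(-R_j^-)$ monomial. At each point, the residues of $\omega_j$ are then all $\ge0$ or all $\le0$. This persists under further admissible blowings-up.

\medskip\noindent\emph{Log-smoothness.} Glue the manifolds $U_\beta\times(\mathbb{P}^1)^n$, with affine fiber coordinates $t_{j,\beta}$, by the translations
\[
t_{j,\beta}-h_{j,\beta}=t_{j,\beta'}-h_{j,\beta'} .
\]
This gives a bundle $B\to M$. Let $D$ be the preimage of $E$. The equations $t_{j,\beta}=h_{j,\beta}$ define an analytic section $\phi:M\to B$. The closed forms $\zeta_j=dt_{j,\beta}+\eta_{j,\beta}$ also glue, and $\phi^*\zeta_j=\omega_j$.

Let $Y$ run through a local basis of $\Der_M(-\log E)$. The fields $Y-\sum_i\eta_{i,\beta}(Y)\,\partial_{t_{i,\beta}}$ are analytic on $U_\beta\times(\mathbb{P}^1)^n$. Together with the tangent bundles of the last $n-j$ factors $\mathbb{P}^1$, they span a subbundle $\cG^j\subset\Der_B(-\log D)$ of corank $j$. On a dense open set it is the kernel of $\zeta_1,\dots,\zeta_j$. So it is globally defined and involutive. Thus $\cG^n\subset\dots\subset\cG^0$ is a chain, and $\phi^{-1}\cG^j=\theta_j$. By Proposition \ref{prop:pull}, after admissible blowings-up all the $\theta_j$ belong to a chain that starts at $0$. Each $\theta_j$ has corank $j$, since $\omega_1\wedge\dots\wedge\omega_j\not\equiv0$.

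\medskip\noindent\emph{The coefficients.} Contract a local generator of $\Omega^m_M(\log E)$ with a basis of $\theta_j$. The result is a nowhere vanishing logarithmic $j$-form $\Theta_j$, and
\[
\omega_1\wedge\dots\wedge\omega_j=c_j\,\Theta_j ,
\]
where $c_j$ is meromorphic with poles in $E$. The fractional ideals $(c_j)$ are globally defined. Multiply them by a power of $\cI_E$ and apply Corollary \ref{cor:princ} with the chain just obtained. All the centers are aligned with $\theta_j$. By Lemma \ref{lem:blow} and (B2), at each blowing-up the pull-back of $\Theta_j$ is the new $\Theta_j$ times a unit and an integer power of $e$. So at the end each $c_j$ is a unit times a Laurent monomial. This proves (1).

Part (2) now follows from Lemma \ref{lem:mon}. If $\cK=\mathbb{Q}$, the entries of each $\alpha_j$ have a common sign, so a nonzero rational multiple of $\alpha_j$ lies in $\mathbb{N}^m$.\qed

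\section{Theorem \ref{thm:tech}: Overview of the proof}\label{sec:overview}

We argue by induction on the length $d$ of the chain, for all $P$ and all $r$ at once. The case $d=0$ is proved in Section \ref{sec:zero}. Let $d\ge1$, and assume the theorem for chains of length $d-1$. We use the operator $\Delta$ of Section \ref{sec:inv}, attached to $\cF_0\subset\cF_1$ and $r$.

Call a sequence of admissible blowings-up \emph{permitted} if its centers lie in the zero sets of the successive transforms of $\cI$ and are aligned as required in Theorem \ref{thm:tech}. By Lemmas \ref{lem:blow} and \ref{lem:trans}, the hypotheses of the theorem still hold after a permitted sequence. We write $\widetilde\cI$ for the transform of $\cI$ at the end of it. The following two propositions are proved in Section \ref{sec:drop}.

\medskip\noindent{\bf Step 1.} Removal of the part that is aligned with $\cF_1$.

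\begin{proposition}\label{prop:one}
If $\Delta^{\nu+1}\cI=\Delta^\nu\cI$, there is a permitted sequence after which $\Delta^\nu\widetilde\cI=\cO$.
\end{proposition}

\noindent{\bf Step 2.} Decrease of the tangency order.

\begin{proposition}\label{prop:two}
If $\nu\ge1$ and $\Delta^\nu\cI=\cO$, there is a permitted sequence after which $\Delta^{\nu}\widetilde\cI=\Delta^{\nu-1}\widetilde\cI$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:tech}]
Let $\nu=\nu(\cI)$. If $\nu=0$, Step 1 is a resolution of $\cI$. If $\nu\ge1$, Steps 1 and 2 together lower the tangency order, and we conclude by induction on $\nu$.
\end{proof}

\begin{example}
In the plane, take $\cF_0=0$, $\cF_1=\langle\partial_y\rangle$ and $\cI=(y^2-z)$. Then $\Delta\cI=(y,z)$ and $\Delta^2\cI=\cO$. Step 2 blows up the origin. In the chart $z=yz'$ we have $\cI'=(y-z')$ and $\cF_1'=\langle y\partial_y-z'\partial_{z'}\rangle$. The ideal $\Delta\cI'=(y,z')$ is not trivial, but it is invariant, so $\nu$ has dropped to $1$. It is removed by the next application of Step 1.
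\end{example}

\section{Theorem \ref{thm:tech}: Chains of length zero}\label{sec:zero}

Let $U$ be a relatively compact neighborhood of $S$, and take the resolution of $\cI|_U$ given by Theorem \ref{thm:Hir}. We show that its centers have type $r$ for $\cF_0$.

Let $\delta$ be a logarithmic vector field near $p\in U$ that preserves $\cI$. We claim that $\delta$ lifts through the resolution and is tangent to every center. For a small neighborhood $W$ of $p$ and small $\varepsilon$, the flow $\varphi_\varepsilon:W\to U$ of $\delta$ preserves $\cI$ and each component of $D$. So the surjective local isomorphisms $\mathrm{id}\sqcup\varphi_\varepsilon:U\sqcup W\to U$ all pull back $(D,\cI)$ to the same data. By functoriality, they all pull back the resolution to the same sequence. Thus the flow preserves the first center and lifts to the first blowing-up, where it preserves the second center, and so on. This proves the claim.

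For each $p\in V(\cI)\cap U$, fix an $r$-frame $(y;\partial;\delta)$. The $\delta_l$ preserve $\cI$, so the claim applies to them. We prove by induction on $t$ that the transform of $\cF_0$ at stage $t$ is log-smooth, and that at each point of $V(\cI_t)$ over $p$ the ideal $\cI_t$ has an $r$-frame whose last part consists of the lifts of the $\delta_l$. Assume this at stage $t$. At a point of $C_t$, such a frame is a frame for $\cI_{C_t}$, and the lifts preserve $\cI_{C_t}$. By Lemma \ref{lem:frame}, $C_t$ has type $r$. Lemmas \ref{lem:blow} and \ref{lem:trans}(1) then give the assertion at stage $t+1$.\qed

\section{Theorem \ref{thm:tech}: Dropping the invariant $\nu$}\label{sec:drop}

We write $\cJ_t$ for the transform of an ideal $\cJ$ after $t$ blowings-up.

\subsection{Proof of Proposition \ref{prop:one}}
By Lemma \ref{lem:Delta}, the ideal $\cJ=\Delta^\nu\cI$ has type $r$ for both $\cF_0$ and $\cF_1$. Apply the induction hypothesis to $\cJ$ and the chain $\cF_1\subset\dots\subset\cF_d$. We get a resolution of $\cJ$ whose centers $C_t$ have type $r$ for $\cF_1$ and are aligned with $\cF_2,\dots,\cF_d$.

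If $\cJ_t$ has type $r$ for both $\cF_0$ and $\cF_1$, then $C_t$ has type $r$ for $\cF_0$, by Lemma \ref{lem:Delta}(3). Then $\cJ_{t+1}$ again has type $r$ for both, by Lemma \ref{lem:trans}. Since $\cI_t\subset\cJ_t\subset\cI_{C_t}$, the sequence is permitted.

For $i\le\nu$ we have $(\Delta^i\cI)_t\subset\cI_{C_t}$. Lemma \ref{lem:trans}(2), applied to $\cF_1$, gives $\Delta^i(\cI_t)=(\Delta^i\cI)_t$ at every stage. At the end, $\Delta^\nu\widetilde\cI$ is the last transform of $\cJ$, which is $\cO$.\qed

\subsection{Centers whose type jumps}
In Step 2 the centers are transverse to the direction $\cF_1/\cF_0$, and $\Delta$ obeys a different rule.

\begin{lemma}\label{lem:jump}
Let $\sigma$ be an admissible blowing-up whose center $C$ has type $r$ for $\cF_0$ and type $r+1$ for $\cF_1$. If $\cJ\subset\cI_C$ has type $r$ for $\cF_0$, then
\[
\Delta(\cJ')=\cJ'+\sigma^*(\Delta\cJ).
\]
\end{lemma}

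\begin{proof}
The formula is clear outside $V(\cJ')$ and outside the exceptional divisor. Let $q\in V(\cJ')$ lie over $p\in C$. Choose $(y;\partial;\delta)$ and $\xi$ for $\cJ$ at $p$, as in Section \ref{sec:inv}. By \eqref{eq:xi} we have $\cO=\Delta\cI_C=\cI_C+\xi(\cI_C)$. So $\xi z$ is a unit for some $z\in\cI_{C,p}$. The $\delta_l$ preserve $\cI_C$, and $\xi y_j=0$. Hence $(y,z;\partial,\xi;\delta)$ is an $(r+1)$-frame for $\cI_C$ and $\cF_1$. By Lemma \ref{lem:blow}, the fields $e\partial_i$, $e\xi$, $\delta_l$ form a basis of $\cF'_{1,q}$.

By \eqref{eq:leib}, $(y/e;e\partial;\delta,e\xi)$ is an $r$-frame for $\cJ'$ and $\cF_1'$, and the $\delta_l$ preserve $\cJ'$. Using Lemma \ref{lem:frame} and \eqref{eq:leib} once more,
\[
\Delta(\cJ')=\cJ'+(e\xi)(\cJ')=\cJ'+\sigma^*\big(\xi(\cJ)\big).
\]
Since $\sigma^*\cJ\subset\cJ'$, the last ideal is $\cJ'+\sigma^*(\Delta\cJ)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:two}}
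Put $\cM=\Delta^{\nu-1}\cI$. By Lemma \ref{lem:Delta}, it has type $r$ for $\cF_0$ and type $r+1$ for $\cF_1$. Apply the induction hypothesis to $\cM$ and the chain $\cF_1\subset\dots\subset\cF_d$. We get a resolution of $\cM$ whose centers have type $r+1$ for $\cF_1$ and are aligned with $\cF_2,\dots,\cF_d$. As in Step 1, Lemmas \ref{lem:Delta}(3) and \ref{lem:trans} show inductively that $\cM_t$ keeps both its types and that $C_t$ has type $r$ for $\cF_0$. Since $\cI\subset\cM$, the sequence is permitted.

Let $\sigma$ be the composite, and let $\cE=\sigma^*\cM$, which is a monomial ideal. For $0\le i\le\nu-1$ we have $\Delta^i\cI\subset\cM$. So the final transform
\[
\cJ^{(i)}=\cE^{-1}\sigma^*(\Delta^i\cI)
\]
is defined, and it has type $r$ for $\cF_0$. Here $\cJ^{(0)}=\widetilde\cI$ and $\cJ^{(\nu-1)}=\cO$.

The formula of Lemma \ref{lem:jump} holds for the composite $\sigma$ as well. This follows by induction on the number of blowings-up, because the pull-back of an ideal is contained in its transform. Therefore
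\begin{equation}\label{eq:rec}
\Delta\cJ^{(i)}=\cJ^{(i)}+\cE\,\cJ^{(i+1)}\qquad(0\le i\le\nu-2).
\end{equation}

Outside $V(\widetilde\cI)$ there is nothing to prove. At a point $q\in V(\widetilde\cI)$, choose a field $\xi$ for $\widetilde\cI$ as in Section \ref{sec:inv}. For any ideal $\cJ\subset\cO_q$, put $\Xi\cJ=\cJ+\xi(\cJ)$. By \eqref{eq:xi}, the operator $\Xi$ agrees with $\Delta$ on all the ideals $\Delta^k\widetilde\cI$ and $\cJ^{(i)}$. It commutes with sums of ideals. It also commutes with multiplication by $\cE$, because $\xi$ is logarithmic and $\cE$ is monomial. From \eqref{eq:rec} and $\Xi\cJ^{(\nu-1)}=\cJ^{(\nu-1)}$, induction on $k$ gives
\[
\Delta^k\widetilde\cI=\Xi^k\cJ^{(0)}=\sum_{i=0}^{\min(k,\,\nu-1)}\cE^i\,\cJ^{(i)}\qquad\text{at }q.
\]
The right side is the same for $k=\nu-1$ and for $k=\nu$. This proves Proposition \ref{prop:two}, and with it Theorems \ref{thm:tech}, \ref{thm:main} and \ref{thm:pull}.\qed

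\begin{thebibliography}{ABTW}

\bibitem[ABTW]{ABTW} D. Abramovich, A. Belotto da Silva, M. Temkin and J. W{\l}odarczyk, \emph{Principalization on logarithmically foliated orbifolds}, arXiv:2503.00926.

\bibitem[AK]{AK} D. Abramovich and K. Karu, \emph{Weak semistable reduction in characteristic 0}, Invent. Math. 139 (2000).

\bibitem[ATW]{ATW} D. Abramovich, M. Temkin and J. W{\l}odarczyk, \emph{Relative desingularization and principalization of ideals}, arXiv:2003.03659.

\bibitem[B1]{B1} A. Belotto da Silva, \emph{Global resolution of singularities subordinated to a 1-dimensional foliation}, J. Algebra 447 (2016); arXiv:1211.2308.

\bibitem[B2]{B2} A. Belotto da Silva, \emph{Local resolution of ideals subordinated to a foliation}, RACSAM 110 (2016); arXiv:1411.5009.

\bibitem[B3]{B3} A. Belotto da Silva, \emph{Local monomialization of a system of first integrals of Darboux type}, Rev. Mat. Iberoam. 34 (2018), 967--1000; arXiv:1411.5333.

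\bibitem[BB]{BB} A. Belotto da Silva and E. Bierstone, \emph{Monomialization of a quasianalytic morphism}, arXiv:1907.09502.

\bibitem[BS]{BS} A. Belotto da Silva and C. Spicer, \emph{On log canonical locally free foliations: local characterisation and relative resolution}, arXiv:2612.13506.

\bibitem[BM]{BM} E. Bierstone and P. D. Milman, \emph{Functoriality in resolution of singularities}, Publ. Res. Inst. Math. Sci. 44 (2008), 609--639.

\bibitem[Can]{Can} F. Cano, \emph{Reduction of the singularities of codimension one singular foliations in dimension three}, Ann. of Math. 160 (2004).

\bibitem[Car]{Car} H. Cartan, \emph{Vari\'et\'es analytiques r\'eelles et vari\'et\'es analytiques complexes}, Bull. Soc. Math. France 85 (1957).

\bibitem[Cut]{Cut} S. D. Cutkosky, \emph{Toroidalization of dominant morphisms of 3-folds}, Mem. Amer. Math. Soc. 190 (2007).

\bibitem[EV]{EV} S. Encinas and O. Villamayor, \emph{A new proof of desingularization over fields of characteristic zero}, Rev. Mat. Iberoam. 19 (2003).

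\bibitem[Gr]{Gr} H. Grauert, \emph{On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math. 68 (1958).

\bibitem[KS]{KS} K. Kato and T. Saito, \emph{On the conductor formula of Bloch}, Publ. Math. IH\'ES 100 (2004).

\bibitem[MP]{MP} M. McQuillan and D. Panazzolo, \emph{Almost \'etale resolution of foliations}, J. Differential Geom. 95 (2013).

\bibitem[Pan]{Pan} D. Panazzolo, \emph{Resolution of singularities of real-analytic vector fields in dimension three}, Acta Math. 197 (2006).

\bibitem[Sei]{Sei} A. Seidenberg, \emph{Reduction of singularities of the differential equation $A\,dy=B\,dx$}, Amer. J. Math. 90 (1968).

\bibitem[W]{W} J. W{\l}odarczyk, \emph{Resolution of singularities of analytic spaces}, Proceedings of the G\"okova Geometry-Topology Conference 2008, 31--63.

\end{thebibliography}

\end{document}
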